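\documentclass[a4paper,UKenglish]{lipics}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\V}{\mathcal{V}}

\title{Halfspace Discrepancy and Agnostic Learning in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a set of red and blue points in $\R^d$. The known algorithms that approximate its maximum halfspace discrepancy to additive error $\eps$ take time exponential in $d$. We show that the two main uses of this computation, anomaly detection and classification, do not need exponential time. From the uncolored points we build a linear space of functions, of dimension $2^{\tO(d^{0.95}/\eps^3)}$, that approximates every halfspace to average error $\eps$. It gives a scan test with power against all halfspaces. It also gives an improper agnostic learning algorithm that comes within $\eps$ of the best halfspace in time $2^{\tO(d^{0.95}/\eps^3)}$, under every distribution on $\R^d$. Nothing is assumed about the noise, the margin, or the precision of the coordinates. The results extend to balls and to Boolean functions of several halfspaces.
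\end{abstract}

\section{Introduction}

Suppose $m$ points $X\subset\R^d$ are split into a red set $R$ and a blue set $B$. Write $\mu_R(A)$ and $\mu_B(A)$ for the share of each color lying in a range $A$, and call $\Phi(A)=|\mu_R(A)-\mu_B(A)|$ its discrepancy. This paper concerns the largest discrepancy $\Phi^*$ of a halfspace, up to an additive error $\eps$, when $d$ is large.

This quantity has two main uses. A scan statistic uses it to decide whether the coloring contains an anomaly or could have arisen by chance. A classifier uses it to predict the color of new points almost as well as the best halfspace does. When the points and colors come from an arbitrary distribution, the second task is \emph{distribution-free agnostic learning}~\cite{KSS94}. Neither use requires the maximizing halfspace itself.

For constant $d$, Matheny and Phillips~\cite{MP18} find an $\eps$-approximate maximizer in time $O(m+\eps^{-d-1/3}\log^{2/3}\frac1\eps)$. They later lowered the exponent to $d$~\cite{MP21}, and there is a matching conditional lower bound~\cite{MOP26}. For growing $d$, sampling and scanning takes $(1/\eps)^{O(d)}$ time. Finding a nearly optimal halfspace is NP-hard~\cite{GR09}. Under standard assumptions, polynomial time is impossible even if the learner may output any classifier~\cite{Dan16,Tie23}. These results leave open whether that learner needs time $2^{\Omega(d)}$.

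Faster algorithms are known under extra assumptions. One may assume a nice distribution, such as a log-concave one~\cite{KKMS08}, or a large margin~\cite{SSS11}. One may restrict to disjunctions, where time $2^{\tO(d^{1/3})}$ suffices~\cite{DKR25}. Closest to our setting, Alman, Patel and Servedio~\cite{APS26} learn any function of $k$ halfspaces over $\R^d$ in time $2^{\sqrt d(\log d)^{O(k)}}$, provided the labels are noise-free. We know of no earlier $2^{o(d)}$ bound for arbitrary labels and distributions on $\R^d$, even for constant $\eps$.

\subparagraph*{Our results.}
We replace the $2^{\Omega(d)}$ ranges of a covering by a linear space of dimension $2^{\tO(d^{19/20}/\eps^3)}$, computed without looking at the colors (Theorem~\ref{thm:space}). Scanning then becomes a projection and learning becomes a regression; see Table~\ref{tbl:results}. The classifier is not a halfspace, and the scan statistic bounds $\Phi^*$ only from above. We do not claim a faster way to find the maximizing halfspace.

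Section~\ref{sec:background} fixes notation and describes a communication game that organizes the construction. Section~\ref{sec:bounded} treats halfspaces whose normal has polynomially bounded length. Either few points are near the boundary, and a polynomial approximates the halfspace, or many are, and the normal can be decoded from far fewer than $d$ bits.

Section~\ref{sec:general} removes the bound on the length, which is the main difficulty. Distances to the boundary may spread over $d$ unrelated scales. A Forster transform then exposes only a $1/d$ fraction of the points at a time, and treating these fractions one by one leads back to exponential time. We show how to settle points at a polynomially better rate. The key step (Lemma~\ref{lem:common}) recovers a normal at all scales at once.

Section~\ref{sec:space} assembles the linear space, and Section~\ref{sec:apps} derives the applications.

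We use several known ideas. Regression against polynomial approximations is from~\cite{KKMS08,SSS11}, and~\cite{DKR25} combines it with guessing. The Forster transform~\cite{For02} is used to expose points of large margin in~\cite{HKLM20,APS26}. Volume as a potential for removing outliers appears in~\cite{DV04}. Our decoder samples coordinates in the spirit of Maurey's method~\cite{Pis81}, and denoises them much as lattice decoders use the gradient of a periodic function~\cite{DRS14}. Lemma~\ref{lem:finish} is close to the halfspace containers of~\cite{BKMS19}.

\begin{table}[b]
\centering
\begin{tabular}{l|c|c}
\hline
Ranges in $\R^d$ & Sample and scan & \textbf{New (improper)}\\ \hline
Halfspaces & $(1/\eps)^{O(d)}$ & $2^{\tO(d^{19/20}/\eps^3)}$\\
Balls & $(1/\eps)^{O(d)}$ & $2^{\tO(d^{19/20}/\eps^3)}$\\
Functions of $k$ halfspaces & $2^{\Omega(kd)}$ & $2^{\tO(k^4d^{19/20}/\eps^3)}$\\ \hline
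\end{tabular}
\caption{\label{tbl:results}Time to learn a classifier within $\eps$ of the best range, for arbitrary distributions and labels, with constant probability of failure.}
\end{table}

\section{Background on Halfspace Range Spaces}
\label{sec:background}

Append a coordinate $1$ to each point and increase $d$ by one. Every halfspace range is then $\{x\in X\mid w\cdot x>0\}$ for a \emph{normal} $w$ with $w\cdot x\ne0$ on $X$. These ranges are unchanged if we scale each point by its own positive factor, or apply an invertible linear map to the span. We call both operations changes of coordinates, and transform $w$ to match. All spaces have dimension at most $d$, and we assume that $d$ exceeds a large absolute constant.

Sets may contain repeated points, and $\eps,\delta\le1/2$. We write $\mu$ and $\E$ for the uniform measure and the average on the set under discussion. For matrices, $\|\cdot\|$ is the operator norm and $\langle\cdot,\cdot\rangle$ is the Frobenius inner product. The notation $\tO$ hides powers of $L=\log(d\log(2m)/\eps)$. We work in the randomized real RAM with elementary functions. Eigenvectors are needed only to constant accuracy, and we indicate where.

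\subsection{Basic Tools}

\subparagraph*{Isotropic position.}
Call $S$ \emph{isotropic} if $\E[xx^T]=I$ and $|x|^2\le2d$ on $S$. Diakonikolas, Tzamos and Kane~\cite{DTK23} give a randomized strongly polynomial Forster transform. It finds a subspace $V\neq0$ containing at least a $\dim(V)/d$ fraction of a given set. It also finds coordinates on $V$ in which these points are unit vectors with $\E[xx^T]\succeq I/(2\dim V)$. The output can be verified, so we ignore its failures. One more linear map makes these points isotropic. By repeating, we partition any subset of $X$ into at most $1+d\ln m$ parts, each isotropic in its own coordinates.

\subparagraph*{Sampling.}
Let $S$ be isotropic and let $Y$ consist of $n$ independent uniform points of $S$. For $A\subset S$ and $A'\subset Y$ write
\[
\Sigma_A=\E[\one_A(x)\,xx^T],\qquad \Gamma_{A'}=\frac1n\sum_{y\in A'}yy^T .
\]
By the matrix Bernstein inequality~\cite{Tro15}, there is a constant $C_0$ such that
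\begin{equation}\label{eq:bern}
\|\Sigma_A\|\le\gamma\ \text{ and }\ n\ge \frac{C_0d\log d}{\gamma}\quad\Longrightarrow\quad
\Pr\big[\|\Gamma_{Y\cap A}-\Sigma_A\|\le\gamma/10\big]\ge0.95 .
\end{equation}
Boolean combinations of $O(d)$ halfspaces of a fixed form have VC-dimension $O(d^2\log d)$. So a sample of size $\poly(d/\eps)$ is an $\frac{\eps}{2d}$-net for them with probability at least $1-\eps/d$~\cite{BEHW89}.

\subparagraph*{Spanners.}
Given a compact set of vectors, choose from it a basis of its span with maximum volume. By Cramer's rule, every vector of the set has coefficients in $[-1,1]$ in this basis. Such a basis is a (barycentric) \emph{spanner}~\cite{AK08}.

\subsection{Protocols}

Alice holds a uniformly random point $x\in X$ and Bob holds a normal $w$. Both know $X$, and they share random coins. They exchange prefix-free messages, and the \emph{cost} is the number of bits sent. The points consistent with the transcript form the \emph{current set}. Given the coins and the transcript, $x$ is uniform on this set.

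The protocol \emph{finishes} $x$ by stopping for good at a current set $T$, with some coordinates on $T$. Its \emph{error} is then
\[
\min_p\ \E_{x\in T}\big|p(x)-\one[w\cdot x>0]\big| ,
\]
where $p$ ranges over polynomials with $0\le p\le 1$ on $T$ and degree at most a parameter $\Delta=\tO(\sqrt d/\eps^2)$. A subprotocol may also return without finishing, and this incurs no error.

Our algorithm will try all messages of Bob, so his choices need not be computable. Everything else must be computable from $X$, the coins and the transcript. For our protocols this takes $\poly(m)\,2^{\tO(d^{9/10})}$ time per message. A message that cannot be interpreted ends its branch.

\section{Normals of Bounded Length}
\label{sec:bounded}

In this section all points are nonzero and satisfy $|x|\le d$. Set $\lambda=d^{1/4}$, $\Lambda=8\lambda\ln d$ and $\rho=d^{-10}$.

\subsection{Stable Sets}

We first split the points into sets on which quadratic forms have light tails. For nonempty $T$ define
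\[
M_T=\rho I+\E_{x\in T}[xx^T],\qquad \Psi(T)=\ln\det M_T-\lambda\ln|T| .
\]
The \emph{own coordinates} of $T$ are given by a linear map taking $M_T$ to $I$. In them, $\Sigma=\E[xx^T]$ equals $I-K$, where $K\succeq0$ is the image of $\rho I$.

Work in these coordinates. Let $P^*$ maximize $\E\langle P,xx^T-\Sigma\rangle^2$, up to a factor $2$, among symmetric $P$ with $\|P\|_F=1$. This is an approximate eigenvector computation. The \emph{test matrices} are $\pm P^*$ and $yy^T/|y|^2$ for $y\in T$. The \emph{test sets} are obtained by deleting one point of $T$, or have the form $\{x\in T\mid\langle P,xx^T-\Sigma\rangle\ge t\}$ for a test matrix $P$. We call $T$ \emph{stable} if $\Psi(T')\ge\Psi(T)$ for every nonempty test set $T'$.

\begin{lemma}\label{lem:stable}
In polynomial time, any set of at most $m$ points can be partitioned into $2^{\tO(d^{3/4})}$ stable sets. In its own coordinates, a stable set $T$ satisfies:
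\begin{itemize}
\item[(S1)] $|x|^2\le2d$ for all $x\in T$;
\item[(S2)] $\|\E[\phi(x)(xx^T-\Sigma)]\|_F^2\le128\lambda^2\,\E|\phi|^2$ for all $\phi:T\to\mathbb C$;
\item[(S3)] $\E_{x}|x\cdot y|^{p+1}\le 8d\,p!\,(2d\Lambda)^{(p-1)/2}$ for all $y\in T$ and integers $p\ge1$.
\end{itemize}
\end{lemma}
\begin{proof}
Pass to a test set of smaller $\Psi$ until none exists. The term $\ln\det M_T$ varies by only $O(d\log d)$, so the resulting stable set keeps an $e^{-O(d\log d/\lambda)}$ fraction of the points. Remove it and repeat. This gives the partition.

Now let $T$ be stable, and let $T'$ be a nonempty test set with $\Sigma'=\E_{x\in T'}[xx^T]$. Put $M=I+\Sigma'-\Sigma$. Stability says that $\lambda\ln\mu(T')\le\ln\det M$.

Suppose $T'$ omits only $x$, and $|T|=n\ge2$. Then
\[
-\frac{\lambda}{n-1}\le\ln\det M\le\tr(\Sigma'-\Sigma)=\frac{\tr\Sigma-|x|^2}{n-1}.
\]
So $|x|^2\le\tr\Sigma+\lambda$, which is also true when $n=1$. This proves (S1). It also shows that $\tr(\Sigma'-\Sigma)\le\lambda$ for every $T'$.

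Next let $T'$ be given by $P$ and $t$. Apply $\ln\det Z\le\tr(Z-I)$ to $Z=(I-P/2)M$, whose eigenvalues are positive. Since $\ln\det(I-P/2)\ge-\frac12\tr P-\frac14$, we get
\[
\ln\det M\le\tr(\Sigma'-\Sigma)+\tfrac14-\tfrac12\langle P,\Sigma'-\Sigma\rangle\le\lambda+\tfrac14-\tfrac t2 .
\]
Hence $\Pr[\langle P,xx^T-\Sigma\rangle\ge t]\le4e^{-t/(2\lambda)}$ for each test matrix $P$. Integrating this for $\pm P^*$ bounds the second moment by $64\lambda^2$ for $P^*$, and so by $128\lambda^2$ for all unit $P$. Cauchy--Schwarz, applied to the real and imaginary parts of $\phi$, gives (S2).

For (S3) let $G=(x\cdot y)^2/|y|^2$. Then $\E G\le1$, $G\le2d$, and $\Pr[G\ge j\Lambda]\le8d^{-4j}$ for integers $j\ge1$. Therefore $\E[Ge^{G/\Lambda}]\le4$. Now use $(G/\Lambda)^{p-1}\le p!\,e^{G/\Lambda}$ and $|y|^2\le2d$.
\end{proof}

\subsection{Decoding a Crowded Boundary}

Bob will send a few coordinates of his normal. They give an unbiased estimate whose noise is much longer than the normal itself. If many points lie near the boundary, then the point set can be used to estimate this noise and subtract it. Let $\Theta=\lceil C_1\eps^{-1}\ln(2/\eps)\rceil$ for a large constant $C_1$.

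\begin{lemma}\label{lem:decode}
Let $T$ be stable, in its own coordinates, and let $w_0$ and $\sigma$ be known to both players. Suppose $|w-w_0|\le\sigma$, $|Kw|\le\sigma/10$, and at least an $\eps$ fraction of $T$ has $|w\cdot x|\le\sigma/(2\Theta)$. Then $\tO(d^{3/4}/\eps^2)$ bits specify a vector $w_1$ with $|w-w_1|\le\sigma/2$.
\end{lemma}
\begin{proof}
Scale so that $\sigma=1$. Round each coordinate of $w-w_0$ to an odd multiple of $1/(4d\Theta)$. Call the result $v$, and let $\tilde w=w_0+v$. No coordinate of $v$ is zero, $|\tilde w-w|\le1/20$, and $|\tilde w\cdot x|\le1/\Theta$ on an $\eps$ fraction of $T$.

\emph{A frequency.} The Fej\'er kernel $1+2\sum_{\theta=1}^\Theta(1-\theta/\Theta)\cos\theta t$ is nonnegative, and is at least $\Theta/2$ when $|t|\le1/\Theta$. Averaging it over $t=\tilde w\cdot x$ gives $\eps\Theta/2\le1+2\sum_\theta|\E e^{\ii\theta\tilde w\cdot x}|$. Since $\eps\Theta/2>1+40(1+\ln\Theta)$, there is an integer $1\le\theta\le\Theta$ such that
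\[
\chi(x)=e^{\ii\theta\tilde w\cdot x}\quad\text{and}\quad a=\E\chi\quad\text{satisfy}\quad|\theta a|\ge20 .
\]

\emph{The message.} Let $s=\theta^2d^{3/4}\ln d$ and $\beta=\theta^2/s$. Draw independent Poisson variables $\nu_j$ with means $sv_j^2$. Define
\[
g_j=\frac{\nu_j}{sv_j},\qquad
\psi(x)=e^{\ii\theta w_0\cdot x}\prod_j\Big(1+\frac{\ii\theta x_j}{sv_j}\Big)^{\nu_j},\qquad
\Xi=\frac{\E_x[\psi(x)\,x]}{\ii\theta a}.
\]
Both $g$ and $\psi$ are determined by $\theta$ and the triples $(j,v_j,\nu_j)$ with $\nu_j>0$. Bob sends these and $a$. The new estimate is $w_1=\Sigma(w_0+g)-\operatorname{Re}\Xi$. With $z=g-v$ we have
\begin{equation}\label{eq:w1}
w_1-w=\operatorname{Re}(\Sigma z-\Xi)+\Sigma(\tilde w-w)-Kw .
\end{equation}

\emph{Moments.} The noise $z$ has mean $0$ and covariance $I/s$. A Poisson variable $\nu$ of mean $b$ satisfies $\E(1+c)^\nu=e^{bc}$ and $\E[(\nu-b)(1+c)^\nu]=bce^{bc}$. So $\phi=\psi/\chi$ satisfies
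\[
\E_\nu\phi(x)=1,\qquad \E_\nu[z\,\phi(x)]=\ii\theta x/s,\qquad \E_\nu\big[\phi(x)\overline{\phi(y)}\big]=e^{\beta x\cdot y}.
\]
Define $\zeta$ by $\phi(x)=1+\ii\theta\,z\cdot x+\zeta(x)$. Then $\E_\nu[\zeta(x)\overline{\zeta(y)}]=\sum_{p\ge2}(\beta\,x\cdot y)^p/p!$, and
\[
\Xi-\Sigma z=\frac{\E_x[\chi x]}{\ii\theta a}+\frac{\E_x[\chi\,(xx^T-\Sigma)]\,z}{a}+\frac{\E_x[\chi\zeta x]}{\ii\theta a}.
\]

The first term has norm at most $1/20$, because $\Sigma\preceq I$ implies $|\E_x[\chi x]|\le1$. By (S2), the second has expected squared norm $O(\lambda^2\theta^2/s)=O(\beta\lambda^2)=o(1)$. For the third,
\[
\E_\nu\big|\E_x[\chi\zeta x]\big|^2=\sum_{p\ge2}\frac{\beta^p}{p!}\,\E_{x,y}\big[\chi(x)\overline{\chi(y)}\,(x\cdot y)^{p+1}\big].
\]
For $p=2$ the inner average equals $\sum_j\|\E_x[\chi x_j\,xx^T]\|_F^2$. Applying (S2) to each function $\chi x_j$ bounds it by $256\lambda^2d+2|\E_x[\chi x]|^2\|\Sigma\|_F^2=O(\lambda^2d)$. For $p\ge3$ we use (S3). Since $\beta\sqrt{2d\Lambda}=o(1)$, the whole sum is
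\[
O(\beta^2\lambda^2d+\beta^3d^2\Lambda)=O(1/\log^2d).
\]

By Markov's inequality, some outcome has $|\Xi-\Sigma z|\le1/4$, $|z|\le4\sqrt d$ and $\sum_j\nu_j\le20s$. Bob uses this outcome. As $|\Xi|=O(\sqrt d)$, sending $a$ with relative error $1/d$ changes $w_1$ by at most $1/20$. So~\eqref{eq:w1} gives $|w_1-w|\le\frac14+\frac1{20}+\frac1{10}+\frac1{20}<\frac12$. The message has $O(sL)$ bits.
\end{proof}

\subsection{Decoding or Approximating}

Bob can repeat Lemma~\ref{lem:decode} for as long as the boundary stays crowded. Once it does not, a polynomial takes over.

\begin{lemma}\label{lem:bounded}
Suppose $|x|\le d$ on the current set and $|w|\le d^3$. There is a protocol of cost $\tO(d^{3/4}/\eps^2)$ that finishes every $x$ with $|w\cdot x|\ge1$. Its expected error is at most $2\eps$ times its probability of finishing.
\end{lemma}
\begin{proof}
Alice names her part $T$ in the partition of Lemma~\ref{lem:stable}. In the own coordinates of $T$ we have $|w|\le d^5$ and $|Kw|^2\le w^TKw\le\rho d^6=d^{-4}$. Start from $w_0=0$ and $\sigma=d^5$. While $\sigma\ge1/d$ and Lemma~\ref{lem:decode} applies, Bob uses it to update $w_0$ and halve $\sigma$. This happens $O(\log d)$ times, and throughout $|(w-w_0)\cdot x|\le\sigma\sqrt{2d}$ on $T$.

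Suppose $\sigma$ drops below $1/d$. Alice says whether $w_0\cdot x$ is above $1/2$, below $-1/2$, or neither. In the first two cases the sign of $w\cdot x$ is known, and $x$ is finished without error. They include every $x$ with $|w\cdot x|\ge1$.

Otherwise less than an $\eps$ fraction of $T$ has $|w\cdot x|\le\sigma/(2\Theta)$, and we finish all of $T$. Alice compares $w_0\cdot x$ with $\pm\sigma\sqrt{2d}$. Outside this interval the sign is known. Inside it, $|w\cdot x|\le2\sigma\sqrt{2d}$. Consider the ramp that rises from $0$ to $1$ across $[-\sigma/(2\Theta),\sigma/(2\Theta)]$. By Jackson's theorem, a $J$-Lipschitz function on $[-1,1]$ is within $O(J/\Delta)$ of a polynomial of degree $\Delta$. So on this range of $w\cdot x$, the ramp is within $\eps$ of a $[0,1]$-valued polynomial of degree $O(\Theta\sqrt d/\eps)$. The total error is at most $2\eps|T|$.
\end{proof}

\section{Normals of Arbitrary Length}
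\label{sec:general}

Set $r=d^{1/20}$ and $\alpha=r^{-4}$. Throughout this section $S$ is isotropic and $|S|\ge1/\alpha$. Let $N$ consist of the $\lceil\alpha|S|\rceil$ points with the largest $|w\cdot x|$, so $\alpha\le\mu(N)\le2\alpha$. Scale $w$ so that
\[
|w\cdot x|\ge1\ \text{ on }N,\qquad |w\cdot x|\le1\ \text{ on }S\setminus N .
\]
The length of $w$ can now be arbitrarily large. Our aim is to finish a fraction $\pi$ of $S$ at expected cost about $\pi d/r$.

\subsection{Finishing from a Subspace}

Say that a subspace $W$ \emph{captures} $w$ if $w$ is within distance $d$ of $W$. The unbounded part of $w$ then has few degrees of freedom, and a net can handle it.

\begin{lemma}\label{lem:finish}
Let $T\subset S$ be the current set, and let both players know a subspace $W$ of dimension $k$ that captures $w$. There is a protocol of cost $\tO(k+d^{3/4}/\eps^2)$ that finishes all of $T\cap N$. If it finishes with probability $\pi$, then its expected error is at most $2\eps\pi+2\eps/d$.
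\end{lemma}
\begin{proof}
Write $w=u+v$ with $u\in W$ and $v\perp W$. Then $|v\cdot x|\le d^2$ on $S$. Let $Y$ be a shared sample of $T$ of size $\poly(d/\eps)$.

Among the $y\in Y$ with $|u\cdot y|\le d^2$, Bob names points $y_1,\dots,y_j$ whose projections to $W$ form a spanner. Let $Z$ be the set of $x$ whose projection to $W$ equals that of $\sum_i a_iy_i$ for some $a\in[-1,1]^j$. Bob also specifies $u'\in W$ with $\one[u'\cdot y>0]=\one[u\cdot y>0]$ on $Y$. To do so he takes the shortest $u'\in W$ with $u'\cdot y\ge1$ or $u'\cdot y\le0$, as appropriate, for each $y$. At most $k$ tight constraints determine it. These messages have $O(kL)$ bits.

If $x\notin Z$, Alice sends $\one[u'\cdot x>0]$ and they finish with this constant. It can be wrong only on two ranges: the set $\{|u\cdot x|\le d^2\}\setminus Z$, and the set where the halfspaces of $u$ and $u'$ disagree. Both miss $Y$, and both are combinations of $O(d)$ halfspaces. With probability $1-\eps/d$, each has measure at most $\eps/(2d)$. This contributes $2\eps/d$ to the expected error.

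If $x\in Z$, use the linear coordinates $(a,x^\perp)$, where $x^\perp$ is the projection of $x$ to $W^\perp$. They have length at most $\sqrt{3d}\le d$. The normal becomes $((u\cdot y_i)_i,v)$, of length at most $d^3$. Apply Lemma~\ref{lem:bounded}.
\end{proof}

Bob can always produce a capturing subspace by listing the part of a sample that falls in $N$.

\begin{lemma}\label{lem:costly}
For any current set $T\subset S$ there is a protocol of cost $\tO(\alpha d/\eps^2)$ that finishes all of $T\cap N$ with probability at least $1/2$. Its error is bounded as in Lemma~\ref{lem:finish}.
\end{lemma}
\begin{proof}
Let $Y$ be a shared sample of $S$ of size $n=\lceil C_0d\log d\rceil$. With probability at least $1/2$ we have $\frac12I\preceq\Gamma_Y\preceq2I$ and $|Y\cap N|\le10\alpha n$. If not, Bob says so and the protocol returns. Otherwise he lists $Y\cap N$. Since $w^T\Gamma_{Y\setminus N}w\le1$, the last term of
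\[
w=\Gamma_Y^{-1}\Gamma_{Y\cap N}\,w+\Gamma_Y^{-1}\Gamma_{Y\setminus N}\,w
\]
has length at most $2\sqrt2$. So $W=\Gamma_Y^{-1}\operatorname{span}(Y\cap N)$ captures $w$. Apply Lemma~\ref{lem:finish}, noting that $\alpha d\ge d^{3/4}$.
\end{proof}

Used on all of $S$, this pays about $\alpha d$ bits for an $\alpha$ fraction, which gains nothing. We need either a cheaply described set in which $N$ has density about $r\alpha$, or a cheaper subspace.

\subsection{One Subspace for Many Normals}

The cheaper subspace comes from the next lemma. It says that if the possible sets of outliers are all spectrally small, then one set can stand in for all of them. The sizes of the values $w\cdot y$ on the outliers play no role.

\begin{lemma}\label{lem:common}
Let $Y'\subset Y$ satisfy $\Gamma_{Y'}\preceq2I$, and let $H$ be a subspace of codimension at most $k$ with $h^T\Gamma_{Y'}h\ge|h|^2/2$ for $h\in H$. Let $\mathcal N$ be a nonempty family of subsets $A\subset Y'$, each with $\|\Gamma_A\|\le\frac1{4(k+1)}$. Then there is a union $U$ of at most $k$ members of $\mathcal N$ such that
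\[
\Gamma_{Y'\setminus U}\preceq16(k+1)^2\,\Gamma_{Y'\setminus A}\qquad\text{for all }A\in\mathcal N .
\]
\end{lemma}
\begin{proof}
Write $|u|_A=(u^T\Gamma_{Y'\setminus A}u)^{1/2}$. This seminorm decreases as $A$ grows. For $t>0$, let $\mathcal W_t$ be the compact set of all $u$ with $|u|\le t$ and $|u|_A\le1$ for some $A\in\mathcal N$. Choose $u_1,\dots,u_j\in\mathcal W_t$, with $j\le k$, whose images modulo $H$ form a spanner for the image of $\mathcal W_t$. Let $A_i$ be a set with $|u_i|_{A_i}\le1$, and let $U=\bigcup_iA_i$.

Take $u\in\mathcal W_t$ with $|u|_A\le1$. Write $u=\sum_ia_iu_i+h$ with $|a_i|\le1$ and $h\in H$. The triangle inequality gives $|h|_{A\cup U}\le k+1$. Since $\|\Gamma_{A\cup U}\|\le1/4$, we also have $|h|^2_{A\cup U}\ge|h|^2/4$. So $|h|\le2(k+1)$, and
\[
|u|_U\le k+\sqrt2\,|h|\le4(k+1).
\]
There are finitely many choices of $U$, so one of them occurs for arbitrarily large $t$. For this $U$, the condition $|u|_A\le1$ implies $|u|_U\le4(k+1)$ for all $u$ and all $A\in\mathcal N$. The claim follows by homogeneity.
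\end{proof}

\subsection{A Round of the Protocol}

For $y\in S$ define
\[
q(y)=y^T\Sigma_Ny=\E_x[\one_N(x)\,(x\cdot y)^2].
\]
Call $y$ \emph{rich} if $q(y)\ge r\alpha d$, and let $Q=\E_y[\one[y\text{ is rich}]\,q(y)]$. Then
\begin{equation}\label{eq:rich}
\Pr[y\text{ is rich}]\le \frac{Q}{r\alpha d}.
\end{equation}
Let $N^*$ be the set of rich points of $N$, and let $N'=N\setminus N^*$. Set $k=\lfloor100r\rfloor$ and $\eta=\frac1{8(k+1)}$. Bob begins by announcing which of three cases holds. In each case, $\pi$ denotes the probability of finishing $x$.

\subparagraph*{Case 1: $Q\ge r$.}
Here Alice can help to locate $N$. The players draw $y_1,\dots,y_d$ from $S$. They form sets $F_1,\dots,F_d$, putting each $x$ in $F_i$ independently with probability $(x\cdot y_i)^2/(4d^2)$. Alice names the first $F_i$ containing her point, if there is one. Bob says whether $y_i$ is rich. If it is, they run Lemma~\ref{lem:costly}.

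By isotropy, a fixed $x$ lies in $F_i$ with probability $|x|^2/(4d^2)\le1/(2d)$. So it avoids all earlier sets with probability at least $1/2$. The probability that $x\in N$ and they run Lemma~\ref{lem:costly} is therefore at least $\frac12\cdot d\cdot Q/(4d^2)$. Hence $\pi\ge Q/(16d)\ge r/(16d)$.

The probability that they run Lemma~\ref{lem:costly} at all is at most $d\,\E_y[\one[y\text{ is rich}]\,|y|^2]/(4d^2)$. By~\eqref{eq:rich} this is at most $Q/(2r\alpha d)$. The expected cost is thus
\[
O(\log d)+\tO\big(Q/(r\eps^2)\big)=\tO\big(\pi d/(r\eps^2)\big).
\]

\subparagraph*{Case 2: $Q<r$ and $\|\Sigma_{N'}\|>\eta$.}
Here Bob can locate part of $N$ by naming a few of its points. Let $u$ be a unit vector with $u^T\Sigma_{N'}u>\eta$, and let $\tilde x=\pm x$ be signed so that $u\cdot\tilde x\ge0$. For a nonempty $C\subset N'$, let $c$ be the mean of $\tilde x$ over $C$. Choose $C$ to maximize $\gamma=\mu(C)|c|^2$, and put $\kappa=\mu(C)$. We need three facts.

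First, $\gamma=\Omega(1/(r\log d))$. Indeed, the points with $(u\cdot x)^2>\eta/2$ contribute at least $\eta/2$ to $u^T\Sigma_{N'}u$. They fall into $O(\log d)$ dyadic classes according to $|u\cdot x|$, and the class with the largest contribution gives the bound.

Second, $c\cdot\tilde x\ge|c|^2/2$ for all $x\in C$. This is clear if $j=|C|$ is $1$. Otherwise it follows by expanding $|jc-\tilde x|^2/(j-1)\le j|c|^2$, which holds by maximality.

Third, $\gamma\le\|\Sigma_C\|$ and no point of $C$ is rich. So
\begin{equation}\label{eq:kappa}
\gamma^2\le\langle\Sigma_C,\Sigma_N\rangle=\E[\one_C\,q]\le\kappa r\alpha d,
\qquad\text{and hence}\qquad \kappa=\Omega\big(r/(d\log^2d)\big).
\end{equation}

Let $s=\lceil64\kappa r\alpha d/\gamma^2\rceil$. By~\eqref{eq:kappa} the rounding changes this by only a constant factor, so $s=O(\kappa d\log^2d/r)$. A shared sample of $d^3$ points of $S$ contains $s$ points of $C$ with probability $1-o(1)$; if not, the round ends. Bob names the first $s$ of them, with their signs. These are independent uniform points of $C$. Let $g$ be their signed mean. Bob also sends the power of two $t\in(|c|^2/8,|c|^2/4]$. Alice says whether her point lies in
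\[
F=\{x\in S\mid |g\cdot x|\ge t\},
\]
and if it does, they run Lemma~\ref{lem:costly}.

For $x\in C$, the variable $g\cdot\tilde x$ has mean at least $|c|^2/2$. Its variance is at most $q(x)/(\kappa s)\le\gamma^2/(64\kappa^2)=|c|^4/64$. By Chebyshev's inequality, $x\in F$ with probability at least $3/4$. Hence $\pi\ge\kappa/4$. On the other hand, isotropy and $\gamma\ge r\alpha$ give
\[
\E\,\mu(F)\le\frac{\E|g|^2}{t^2}\le\frac{64(|c|^2+2d/s)}{|c|^4}\le\frac{64\kappa}{\gamma}+\frac{2\kappa}{r\alpha}=O\Big(\frac{\kappa}{r\alpha}\Big).
\]
The expected cost is $O(s\log d)+\tO(\kappa d/(r\eps^2))=\tO(\pi d/(r\eps^2))$.

\subparagraph*{Case 3: $Q<r$ and $\|\Sigma_{N'}\|\le\eta$.}
Here Bob needs to describe only $N^*$, which is tiny. By~\eqref{eq:rich}, $\mu(N^*)\le1/(\alpha d)$. Also $\|\Sigma_{N^*}\|_F^2\le\langle\Sigma_{N^*},\Sigma_N\rangle\le Q<r$, so $\Sigma_{N^*}$ has at most $k$ eigenvalues above $0.1$.

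Let $Y$ be a shared sample of $S$ of size $n=\lceil C_0d\log d/\eta\rceil$. By~\eqref{eq:bern} and Markov's inequality, with probability at least $3/4$ all of the following hold:
\begin{gather*}
\|\Gamma_Y-I\|\le0.1,\qquad \|\Gamma_{Y\cap N^*}-\Sigma_{N^*}\|\le0.1,\qquad \|\Gamma_{Y\cap N'}\|\le2\eta,\\
|Y\cap N^*|\le20n/(\alpha d),\qquad |Y\cap N'|\le40\alpha n .
\end{gather*}
If they do not, the round ends. Otherwise Bob lists $Y\cap N^*$, using $\tO(r^5)$ bits.

Let $Y'=Y\setminus N^*$. Then $\Gamma_{Y'}\succeq0.8I-\Sigma_{N^*}$ has at most $k$ eigenvalues below $0.7$. Diagonalizing it to constant accuracy gives a subspace $H$ as in Lemma~\ref{lem:common}. Let $\mathcal N$ be the family of \emph{all} $A\subset Y'$ with $|A|\le40\alpha n$ and $\|\Gamma_A\|\le2\eta$. The set $U$ of Lemma~\ref{lem:common} can be found by exhaustive search, in time $n^{O(k\alpha n)}=2^{\tO(d^{9/10})}$. This search needs no communication.

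Put $\Gamma=\Gamma_{Y'\setminus U}$. The set $A=Y\cap N'$ belongs to $\mathcal N$, and $w^T\Gamma_{Y'\setminus A}w\le1$. Therefore $w^T\Gamma w\le16(k+1)^2$. Since $\|\Gamma_U\|\le1/4$, we have $h^T\Gamma h\ge|h|^2/4$ on $H$. So
\[
W=\{u\mid u^T\Gamma h=0\text{ for all }h\in H\}
\]
is a complement of $H$, and has dimension at most $k$. Writing $w=u+h$ with $u\in W$ and $h\in H$ gives $|h|^2/4\le h^T\Gamma h\le w^T\Gamma w$. Thus $|h|\le8(k+1)\le d$, and $W$ captures $w$.

The players now run Lemma~\ref{lem:finish} on all of $S$. Hence $\pi\ge\alpha/2$. The cost is $\tO(d^{3/4}/\eps^2)$, which is $\tO(\pi d/(r\eps^2))$ because $\alpha d/r=d^{3/4}$.

\medskip
In each case Lemma~\ref{lem:finish} is called at most once, and $\pi\ge1/d$. We have proved the following.

\begin{lemma}\label{lem:round}
For an isotropic set $S$ with $|S|\ge1/\alpha$, there is a protocol with the following guarantee for every normal $w$. It finishes with some probability $\pi=\Omega(r/(d\log^2d))$, its expected cost is $\tO(\pi d^{19/20}/\eps^2)$, and its expected error is at most $4\eps\pi$.
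\end{lemma}

\section{A Linear Space for All Halfspaces}
\label{sec:space}

The full protocol proceeds in rounds until $x$ is finished. In each round, the current set is partitioned into isotropic parts and Alice names hers, using $O(L)$ bits. If it has fewer than $1/\alpha$ points, she names her point and they finish without error. Otherwise they run Lemma~\ref{lem:round}. The lower bound on $\pi$ absorbs the $O(L)$ extra bits.

Fix $w$, and let $\pi_t$ be the probability of finishing in round $t$. Round $t$ contributes at most $\ell_0\pi_t$ to the expected cost, where $\ell_0=\tO(d^{19/20}/\eps^2)$. It contributes at most $4\eps\pi_t$ to the expected error. Since $\sum_t\pi_t\le1$, the protocol has expected cost at most $\ell_0$ and expected error at most $4\eps$. By Markov's inequality, it uses more than $\ell=\ell_0/\eps$ bits with probability at most $\eps$.

The algorithm does not know $w$. It explores every transcript of at most $\ell$ bits, with fresh coins at each node. For each transcript that finishes at a set $T$, it records all functions $\one_T(x)\,p(x)$, where $p$ is a monomial of degree at most $\Delta$ in the coordinates of $T$. This gives at most $2^{\ell+1}(d+1)^\Delta$ functions on $X$.

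For a fixed $w$, the sets $T$ reached under Bob's strategy are disjoint. Take the best polynomial on each of them, and $0$ on the remaining points. The result is a function $f:X\to[0,1]$ in the span of the recorded functions. Its expected average distance from $\one[w\cdot x>0]$ is at most $5\eps$, so this distance is at most $10\eps$ with probability at least $1/2$.

There are at most $(m+1)^d$ halfspace ranges. The span of $O(d\log(2m)+\log\frac1\delta)$ independent runs therefore serves all of them with probability $1-\delta$. Rescaling $\eps$ gives our main theorem.

\begin{theorem}\label{thm:space}
Let $X$ be any $m$ points in $\R^d$, and let $D=2^{\tO(d^{19/20}/\eps^3)}\log\frac1\delta$. In time $\poly(m,D)$ we can compute a linear space $\V$ of functions on $X$, of dimension at most $D$, such that the following holds with probability at least $1-\delta$. For every halfspace $A$ there is an $f\in\V$ with $0\le f\le1$ and
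\[
\frac1m\sum_{x\in X}|f(x)-\one_A(x)|\le\eps .
\]
\end{theorem}

\section{Applications to Scanning and Classification}
\label{sec:apps}

In this section, norms and orthogonality of functions refer to the uniform measure on $X$.

\subparagraph*{Scan statistics.}
Suppose $R$ and $B$ partition $X$ into equal halves. Let $\chi$ be $2$ on $R$ and $-2$ on $B$, so that $\Phi(A)=|\E[\chi\one_A]|$. Our statistic $\Upsilon$ is the norm of the orthogonal projection of $\chi$ onto $\V$.

If $f$ approximates $A$ as in Theorem~\ref{thm:space}, then $f$ has norm at most $1$, and $\Phi(A)\le|\E[\chi f]|+2\eps\le\Upsilon+2\eps$. Now suppose the balanced coloring is uniformly random. The space $\V$ does not depend on the colors, and each function of norm $1$ has expected squared inner product at most $4/(m-1)$ with $\chi$. Summing over an orthonormal basis gives the following.

\begin{theorem}\label{thm:scan}
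Let $|R|=|B|=m/2$. In time $\poly(m,D)$ we can compute a statistic $\Upsilon$ such that $\Phi^*\le\Upsilon+2\eps$ with probability at least $1-\delta$. For a random balanced coloring of any point set, $\E[\Upsilon^2]\le4D/(m-1)$. So once $m>1+4D/(\eps^2\delta)$, the test $\Upsilon>\eps$ has level $\delta$, and it detects each coloring with $\Phi^*>3\eps$ with probability at least $1-\delta$.
\end{theorem}

\subparagraph*{Classification.}
Tests of this kind are closely tied to agnostic learning~\cite{KL18}, but a direct argument is short. Consider any distribution on labeled points $(x,y)\in\R^d\times\{0,1\}$. Let $\mathsf{opt}$ be the infimum of the error of a halfspace.

Draw $m$ examples and compute $\V$ from the unlabeled points, with failure probability $\eps$. We take $m\ge D/\eps^3$. This is possible with $m=2^{\tO(d^{19/20}/\eps^3)}$, because the exponent of $D$ depends on $m$ only through $\log\log m$. Let $\varphi(x)$ list the values at $x$ of an orthonormal basis of $\V$, so $\E|\varphi(x)|^2\le D$. By Theorem~\ref{thm:space}, there is a coefficient vector $c^*$ of length at most $1$ whose average loss $|c^*\cdot\varphi(x)-y|$ on the sample is $\mathsf{opt}+O(\eps)$ in expectation.

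Run stochastic subgradient descent on this loss, from $c=0$ with step size $1/\sqrt{nD}$. Use $n=\lceil D/\eps^2\rceil$ examples drawn from the sample with replacement. The average iterate $\bar c$ has expected loss at most that of $c^*$ plus $\sqrt{D/n}\le\eps$~\cite[Chapter 14]{SB14}. Predict $\one[\bar c\cdot\varphi(x)>\xi]$, with $\xi$ uniform in $[0,1]$. This errs with probability at most $|\bar c\cdot\varphi(x)-y|$. So at a uniformly random index $i$ of the sample, the prediction is wrong with probability $\mathsf{opt}+O(\eps)$.

The descent reads the label of example $i$ with probability at most $n/m\le2\eps$. Replacing that label by $0$ thus changes the error by $O(\eps)$. The procedure is now a classifier: it stores the coins, the index $i$ and the other $m-1$ examples, and it inserts a query point at position $i$. Its expected error is $\mathsf{opt}+O(\eps)$. By Markov's inequality its error is $\mathsf{opt}+O(\eps)$, with a larger constant, with probability at least $\eps/2$. We build $O(\frac1\eps\log\frac1\delta)$ such classifiers, keep the best on a fresh validation sample, and rescale $\eps$.

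\begin{theorem}\label{thm:learn}
For every distribution on $\R^d\times\{0,1\}$, using $2^{\tO(d^{19/20}/\eps^3)}\poly(\log\frac1\delta)$ examples and time, we can find a classifier that has error at most $\mathsf{opt}+\eps$ with probability at least $1-\delta$. The classifier can be evaluated in the same time.
\end{theorem}

Suppose red and blue points are drawn from two unknown distributions. In their equal mixture, predicting red on $A$ has error $(1-\mu_R(A)+\mu_B(A))/2$. So Theorem~\ref{thm:learn} finds a region $\hat A$ whose discrepancy \emph{between the two distributions} is at least $\Phi^*-2\eps$.

\subparagraph*{Balls and other ranges.}
The lifting $x\mapsto(x,|x|^2)$ turns balls into halfspaces in one more dimension, so all three theorems hold for balls.

Next let $G$ be any Boolean function of $k$ halfspaces. Apply Theorem~\ref{thm:space} with accuracy $\eps/k$, and let $f_1,\dots,f_k$ approximate the halfspaces. The multilinear extension of $G$ maps $[0,1]^k$ to $[0,1]$ and is $1$-Lipschitz in each variable. So $G(f_1,\dots,f_k)$ approximates the range to average error $\eps$. It lies in the span of the products of at most $k$ basis functions of $\V$. The arguments above apply unchanged to this span.

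\begin{theorem}\label{thm:functions}
Theorems~\ref{thm:space}, \ref{thm:scan} and~\ref{thm:learn} hold for the class of all Boolean functions of $k$ halfspaces in $\R^d$, with $d^{19/20}/\eps^3$ replaced by $k^4d^{19/20}/\eps^3$.
\end{theorem}

A polynomial dependence on $1/\eps$ in the exponent should be expected, since statistical query algorithms need time $d^{\Omega(1/\eps^2)}$ already for Gaussian points~\cite{DKPZ21}. We have no reason to think that $19/20$ is the right exponent of $d$.

\end{document}
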